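\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathcal J}
\newcommand{\Pk}{\mathcal P}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\begin{document}

\title[Packing measure]{Packing measure of escaping and Julia sets for entire functions of arbitrary growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the escaping set of every transcendental entire function has packing dimension $2$, and that so does the Julia set unless there is a multiply connected Fatou component. This removes the growth hypothesis from a theorem of Bergweiler. In fact, these sets have infinite packing measure for a gauge function $h(t)=t^2g(t)$, with $g$ non-increasing, whenever $\int_0 t/h(t)\,dt$ converges. The test is exact: if the integral diverges and $g(t^2)=O(g(t))$, then some function of bounded type has Julia set and escaping set of measure zero.
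\end{abstract}

\maketitle

\section{Main results and outline}

\subsection{Introduction and main results}
Throughout, $f$ denotes a transcendental entire function and $f^n$ its $n$-th iterate. The largest open set on which $(f^n)$ is normal is the \emph{Fatou set}, and its complement is the \emph{Julia set} $\J(f)$. The points whose orbits tend to $\infty$ form the \emph{escaping set} $I(f)$. Write $M(r)=\max_{|z|=r}|f(z)|$, and fix $R>0$ such that $M(r)>r$ for $r\geq R$. The \emph{fast escaping set} \cite{BH,RS12} is
\[
A(f):=\bigcup_{j\geq0}f^{-j}(A_R(f)),\qquad
A_R(f):=\{z:|f^n(z)|\geq M^n(R)\text{ for all }n\geq0\}.
\]
It is a subset of $I(f)$ and does not depend on $R$. The class $\mathcal B$ of functions of \emph{bounded type} consists of those $f$ whose critical and finite asymptotic values form a bounded set. For such functions $I(f)\subset\J(f)$, and all Fatou components are simply connected \cite{EL}.

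We are interested in lower bounds for the size of these sets that hold whatever $f$ is. In this paper a \emph{gauge function} is a continuous increasing function $h:[0,\infty)\to[0,\infty)$ with $h(0)=0$ for which
\[
g(t):=h(t)/t^2
\]
is non-increasing. Only the behaviour of $h$ near $0$ will matter. For $E\subset\C$ and $\delta>0$, let $\Pk^h_\delta(E)$ be the supremum of $\sum h(r_i)$ over all finite families of disjoint closed disks with centers in $E$ and radii $r_i<\delta$. Put
\[
\Pk_0^h(E):=\lim_{\delta\to0}\Pk_\delta^h(E),\qquad
\Pk^h(E):=\inf\Big\{\sum_{i=1}^\infty\Pk_0^h(E_i):E\subset\bigcup_{i=1}^\infty E_i\Big\}.
\]
Then $\Pk^h$ is the \emph{packing measure} with respect to $h$; see \cite{TT}. The \emph{packing dimension} $\dimP E$ is the value of $s$ at which the measure for $h(t)=t^s$ drops from $\infty$ to $0$. It is at least the Hausdorff dimension of $E$.

The Hausdorff dimension depends on the growth of $f$. McMullen \cite{McM} found that $\J(\lambda e^z)$ has dimension $2$, and Bara\'nski \cite{Bar} and Schubert \cite{Sch} extended this to all $f\in\mathcal B$ of finite order. Peter \cite{Pet} refined their theorem by means of gauge functions depending on the order. Results outside $\mathcal B$, under assumptions on the regularity of growth or on the zeros, are in \cite{BK,Ding,Six}. For rapidly growing $f\in\mathcal B$ the Julia set can have any dimension between $1$ and $2$ \cite{Sta,BKS}, and the escaping set can have dimension $1$ \cite{ReS}. Fu and Su \cite{FS} have recently realized every $d\in[1,2]$ as the dimension of $I(f)$ for a function with finitely many singular values. Nor does a bound on the order guarantee positive area: Bergweiler and Cui \cite{BC} constructed functions of every positive order whose escaping sets are null sets.

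The packing dimension behaves differently. Rippon and Stallard \cite{RS05b} proved that $\dimP\J(f)=2$ for all $f\in\mathcal B$. Bergweiler \cite{Ber12} replaced the class $\mathcal B$ by the condition
\begin{equation}\label{growth}
\liminf_{r\to\infty}\frac{\log\log M(r)}{\log\log r}=\infty .
\end{equation}
Under \eqref{growth} he showed that $\dimP I(f)=2$, and that $\dimP(I(f)\cap\J(f))=2$ if no Fatou component is multiply connected. The restriction on the Fatou components is needed, since Bishop \cite{Bis} constructed a Julia set of packing dimension $1$, and Burkart \cite{Bur} obtained values strictly between $1$ and $2$. As far as we know, it has remained open whether \eqref{growth} is needed. This condition excludes all functions that grow slowly along some sequence of radii, and there are functions of arbitrarily slow growth without multiply connected Fatou components \cite{Boy}. We show that it can be omitted.

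\begin{theo}\label{main1}
For every transcendental entire function $f$,
\[
\dimP A(f)=\dimP I(f)=2 .
\]
If $f$ has no multiply connected Fatou component, then also
\[
\dimP\big(A(f)\cap\J(f)\big)=\dimP\J(f)=2 .
\]
\end{theo}

So multiply connected Fatou components, which occur in the examples of Bishop and Burkart, must occur whenever $\dimP\J(f)<2$. Theorem \ref{main1} is the case $h(t)=t^s$, $0<s<2$, of the following result, which appears to be new even in the class $\mathcal B$.

\begin{theo}\label{main2}
Let $h$ be a gauge function with
\begin{equation}\label{test}
\int_0^1\frac{t}{h(t)}\,dt<\infty,
\end{equation}
and let $f$ be a transcendental entire function. Then $\Pk^h(A(f))=\infty$. If $f$ has no multiply connected Fatou component, then $\Pk^h(A(f)\cap\J(f)\cap V)=\infty$ for every open set $V$ that meets $\J(f)$.
\end{theo}

Our last theorem says that \eqref{test} is the right condition.

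\begin{theo}\label{main3}
Let $h(t)=t^2g(t)$ be a gauge function such that $g(t^2)=O(g(t))$ as $t\to0$ and the integral in \eqref{test} diverges. Then there exists $f\in\mathcal B$ with $\Pk^h(\J(f))=\Pk^h(I(f))=0$.
\end{theo}

For example, all escaping sets have infinite packing measure with respect to
\[
h(t)=t^2\log(1/t)\,\big(\log\log(1/t)\big)^\beta
\]
if and only if $\beta>1$.

The starting point for Theorem \ref{main2} is the mechanism of \cite{Pet}, which in turn builds on \cite{AB}. The growth of the maximum modulus limits how thin the region of expansion can be. The Cauchy--Schwarz inequality converts this into an area estimate, and a gauge function records the result. In \cite{Pet} this is done for $f$ near $\infty$, and the finite order of $f$ makes the estimate uniform enough to be iterated. We apply the mechanism just once, to a high iterate $f^n$ on a small fixed disk. We cut the disk into rings on which the rate of growth of $f^n$ is almost constant. Each ring contributes an area comparable to the square of its width, and the widths add up to a fixed amount however fast or irregularly $f$ grows.

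Several ingredients are borrowed. In place of tracts we use disks around points of maximum modulus, as in the approach to Wiman--Valiron theory of Macintyre \cite{Mac} and of Bergweiler, Rippon and Stallard \cite{BRS}. Sets on which the logarithmic derivative is large were used to estimate dimensions in \cite{BK,Ber12}. Conditions similar to \eqref{test} are familiar from Domar's work on subharmonic majorants \cite{Dom}. The functions in Theorem \ref{main3} are Cauchy integrals of the kind used in \cite[Part III, Problem 158]{PS}, \cite{Sta} and \cite{Rem}.

Section 2 collects notation, known facts about $A(f)$ and two lemmas on packing measure. Theorem \ref{main2} is proved in section 3 and Theorem \ref{main3} in section 4.

\section{Notations and preliminaries}

\subsection{Notations}
We write $D(z,r)$ for the open disk of radius $r$ around $z$, and $\mathbb D:=D(0,1)$. Lebesgue measure in the plane is denoted by $dA$, the area of a set $E$ by $|E|$, and its indicator function by $\one_E$. For $x\in\mathbb R$ let $\mathbb H_x:=\{z:\Re z>x\}$. If $G$ is holomorphic near $\overline{D(z_0,r)}$, then
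\[
M(z_0,r,G):=\max_{|z-z_0|=r}|G(z)|.
\]
The letters $c$ and $C$ stand for positive constants that may change from line to line.

\subsection{Preliminaries}

\subsubsection{The fast escaping set}
We use without comment that $\J(f)$ is perfect and completely invariant and that periodic points are dense in it; see \cite{Ber93}. The set $A_R(f)$ is closed. Since $M$ is strictly increasing, $|w|<M^i(R)$ implies $|f(w)|<M^{i+1}(R)$. Therefore
\begin{equation}\label{levels}
A_R(f)=f^{-n}\big(A_{M^n(R)}(f)\big)\qquad\text{for all }n\geq0 .
\end{equation}

\begin{theo}\label{known}
Let $f$ be a transcendental entire function, and let $R>0$ be any number such that $M(r)>r$ for $r\geq R$.
\begin{enumerate}
\item[(a)] The set $A(f)\cap\J(f)$ is dense in $\J(f)$.
\item[(b)] Every multiply connected Fatou component is contained in $A(f)$.
\item[(c)] If there is no multiply connected Fatou component, then every component of $A_R(f)\cap\J(f)$ is unbounded.
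\end{enumerate}
\end{theo}

Part (a) follows from Montel's theorem, because the set in question is completely invariant and is non-empty by \cite{BH}. Part (b) is \cite[Theorem 2]{RS05a}, and (c) is \cite[Theorem 1.3]{RS12}.

\subsubsection{Koebe's theorem and omitted continua}
By Koebe's one-quarter theorem, the image of a univalent function $\Psi$ on $D(a,r)$ contains $D(\Psi(a),r|\Psi'(a)|/4)$. This has the following classical consequence.

\begin{lemm}\label{omit}
Let $\Gamma\subset\C$ be closed, connected and unbounded, with $0\in\Gamma$. If $G$ is holomorphic in $D(z,\delta)$ and takes no value in $\Gamma$, then $\delta|G'(z)|\leq4|G(z)|$.
\end{lemm}

\begin{proof}
The image of $G$ lies in a component $U$ of $\C\setminus\Gamma$, and $U$ is simply connected. Let $\Psi:\mathbb D\to U$ be conformal with $\Psi(0)=G(z)$. Schwarz's lemma gives $\delta|G'(z)|\leq|\Psi'(0)|$. Since $0\notin U$, Koebe's theorem gives $|\Psi'(0)|\leq4|G(z)|$.
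\end{proof}

\subsection{Two lemmas on packing measure}
Both lemmas are of a standard type. The first is the category argument that is also behind the results of \cite{RS05b,Ber12}.

\begin{lemm}\label{baire}
Let $E\subset\C$ be closed, and suppose that $\Pk_0^h(E\cap D)=\infty$ for every open disk $D$ with center in $E$. Then $\Pk^h(E\cap V)=\infty$ for every open set $V$ that meets $E$.
\end{lemm}

\begin{proof}
Let $E\cap V\subset\bigcup E_i$. By Baire's theorem there are an index $i$ and a disk $D$ with center in $E$ such that $E\cap D\subset\overline{E_i}$. Finitely many disjoint closed disks stay disjoint when their centers are moved slightly. Hence $\Pk^h_0(E_i)=\Pk_0^h(\overline{E_i})=\infty$.
\end{proof}

\begin{lemm}\label{integral}
Let $E\subset\C$ be closed with $|E|=0$. If $g(\dist(z,E))$ is locally integrable in a neighborhood of $E$, then $\Pk^h(E)=0$.
\end{lemm}

\begin{proof}
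Let $E'\subset E$ be compact, and let $E'_\delta$ be its $\delta$-neighborhood. For $x\in E'$ we have $g(\dist(z,E))\geq g(r)$ almost everywhere in $D(x,r)$. Thus
\[
\pi\,\Pk_\delta^h(E')\leq\int_{E'_\delta}g(\dist(z,E))\,dA(z).
\]
The right side tends to $0$ with $\delta$ by dominated convergence. So $\Pk^h_0(E')=0$, and $E$ is a countable union of such sets $E'$.
\end{proof}

\section{The estimate from below}

\subsection{Preparations}
We first bound a logarithmic derivative in the mean.

\begin{lemm}\label{logder}
Let $\varphi$ be holomorphic near $\overline{\mathbb D}$, with $|\varphi|\leq1$ in $\mathbb D$ and $\varphi(0)\neq0$. Then
\[
\int_{D(0,1/2)}\Big|\frac{\varphi'}{\varphi}\Big|\,dA\leq4\pi\log\frac1{|\varphi(0)|}.
\]
\end{lemm}

\begin{proof}
Write $\varphi=Be^{-H}$, where $B$ is the finite Blaschke product formed with the zeros $a_j$ of $\varphi$ in $\mathbb D$ and $\Re H\geq0$. Then
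\[
\log\frac1{|\varphi(0)|}=\Re H(0)+\sum_j\log\frac1{|a_j|}.
\]
For $|\xi|<1/2$ we have $|H'(\xi)|\leq2\Re H(0)/(1-|\xi|)^2\leq8\Re H(0)$ and
\[
\Big|\frac{B'(\xi)}{B(\xi)}\Big|\leq\sum_j\frac{1-|a_j|^2}{|\xi-a_j|\,|1-\overline{a_j}\xi|}\leq\sum_j\frac{4\log(1/|a_j|)}{|\xi-a_j|}.
\]
The disk $D(0,1/2)$ has area $\pi/4$, and the integral of $1/|\xi-a|$ over it is at most $\pi$ for every $a$. The lemma follows.
\end{proof}

The next proposition is the main step. It involves no dynamics, and it requires no upper bound for $G$.

\begin{prop}\label{key}
Let $h(t)=t^2g(t)$ satisfy \eqref{test}, and let $\Gamma$ be as in Lemma \ref{omit}. Let $G$ be a non-constant holomorphic function in $D(z_0,3r)$ such that
\[
M(z_0,r,G)\geq2^N M(z_0,r/2,G)
\]
for some $N\geq10^5$. Put $Z:=\{z\in D(z_0,3r):G(z)\in\Gamma\}$ and $\delta:=25r/N$. Then
\[
\Pk_\delta^h(Z)\geq10^{-5}r^2\Big(\int_0^\delta\frac{dt}{t\,g(t)}\Big)^{-1}.
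\]
\end{prop}

\begin{proof}
\emph{The rings.} By Hadamard's three circles theorem, $m(s):=\log M(z_0,e^s,G)$ is convex for $s<\log(3r)$. Its right derivative $m'$ is non-decreasing. With $s_0:=\log r$ the hypothesis gives $m'(s_0)\geq N$. Let $\eta:=1/64$ and $q:=1+\eta$, and define the integer $k_0$ by $q^{k_0}\leq N<q^{k_0+1}$. The sets
\[
I_k:=\{s\in[s_0,s_0+1]:q^k\leq m'(s)<q^{k+1}\},\qquad k\geq k_0,
\]
are intervals that partition $[s_0,s_0+1]$, and only finitely many are non-empty. Let $\theta_k$ be the length of $I_k$, and let $\mathcal K$ be the set of those $k$ for which $\theta_k\geq192q^{-k}$. Since
\[
\sum_{k\geq k_0}192q^{-k}=192\cdot65\,q^{-k_0}<\frac{192\cdot65\,q}{N}<\frac12,
\]
we have
\begin{equation}\label{widths}
\sum_{k\in\mathcal K}\theta_k\geq\frac12 .
\end{equation}
For $k\in\mathcal K$ let $s_k^*$ be the midpoint of $I_k$ and put $\rho_k:=\theta_k/2$. The rings
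\[
R_k:=\{z:\big|\log|z-z_0|-s_k^*\big|<\rho_k\}
\]
are pairwise disjoint subsets of $D(z_0,3r)$.

\emph{A large logarithmic derivative in each ring.} Fix $k\in\mathcal K$. Choose $\zeta_k$ with $\Re\zeta_k=s_k^*$ and $\log|G(z_0+e^{\zeta_k})|=m(s_k^*)$. Put
\[
z(\xi):=z_0+e^{\zeta_k+\rho_k\xi},\qquad
\varphi(\xi):=G(z(\xi))\exp\big(-m(s_k^*)-q^k\rho_k\xi-\eta q^k\rho_k\big).
\]
By the definition of $I_k$,
\[
m(s_k^*+x)\leq m(s_k^*)+q^kx+\eta q^k|x|\qquad\text{for }|x|\leq\rho_k .
\]
Hence $|\varphi|\leq1$ in $\mathbb D$, while $\log(1/|\varphi(0)|)=\eta q^k\rho_k$. By Lemma \ref{logder}, the part of $D(0,1/2)$ where $|\varphi'/\varphi|>q^k\rho_k/2$ has area at most $8\pi\eta=\pi/8$. Let $S_k$ be the image under $\xi\mapsto z(\xi)$ of the remaining part. This map is injective on $\mathbb D$, and its derivative has modulus at least $\rho_kr$ there. Therefore
\begin{equation}\label{areaS}
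|S_k|\geq\frac\pi8\rho_k^2r^2=\frac{\pi}{32}\theta_k^2r^2 .
\end{equation}
Since
\[
\frac{\varphi'(\xi)}{\varphi(\xi)}=\rho_k\Big((z-z_0)\frac{G'(z)}{G(z)}-q^k\Big)\qquad\text{for }z=z(\xi),
\]
and $|z-z_0|\leq er$ in $R_k$, we also have
\begin{equation}\label{large}
\Big|\frac{G'(z)}{G(z)}\Big|\geq\frac{q^k}{2er}\qquad\text{for }z\in S_k .
\end{equation}

\emph{The packing.} Let $\delta_k:=24rq^{-k}$. Points of $S_k$ satisfy $|\log|z-z_0|-s_k^*|<\theta_k/4$. So their distance from the complement of $R_k$ is at least $r\theta_k/4$, which is at least $2\delta_k$ because $k\in\mathcal K$. By \eqref{large}, $\delta_k|G'/G|\geq12/e>4$ on $S_k$. Lemma \ref{omit} now shows that $D(z,\delta_k)$ meets $Z$ for every $z\in S_k$.

Among the points of $Z$ at distance less than $\delta_k$ from $S_k$, choose a maximal subset whose mutual distances exceed $2\delta_k$. Let $n_k$ be its cardinality. The closed disks of radius $\delta_k$ around these points are disjoint and lie in $R_k$. The disks of radius $3\delta_k$ around them cover $S_k$. By \eqref{areaS},
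\[
n_k\delta_k^2\geq\frac{|S_k|}{9\pi}\geq\frac{\theta_k^2r^2}{288}.
\]
We use these disks for all $k\in\mathcal K$ simultaneously. They are disjoint, and their radii are less than $\delta_{k_0-1}<24q^2r/N<\delta$. The Cauchy--Schwarz inequality and \eqref{widths} yield
\[
\Pk_\delta^h(Z)\geq\sum_{k\in\mathcal K}n_k\delta_k^2\,g(\delta_k)\geq\frac{r^2}{288}\sum_{k\in\mathcal K}\theta_k^2g(\delta_k)\geq\frac{r^2}{1152}\Big(\sum_{k\geq k_0}\frac1{g(\delta_k)}\Big)^{-1}.
\]
As $g$ is non-increasing,
\[
\sum_{k\geq k_0}\frac{\log q}{g(\delta_k)}\leq\sum_{k\geq k_0}\int_{\delta_k}^{\delta_{k-1}}\frac{dt}{t\,g(t)}\leq\int_0^\delta\frac{dt}{t\,g(t)}.
\]
Since $(\log q)/1152>10^{-5}$, the proof is complete.
\end{proof}

Near an escaping point of the Julia set, the iterates satisfy the hypothesis of Proposition \ref{key} with $N$ as large as we like.

\begin{lemm}\label{ratio}
Let $z_0\in I(f)\cap\J(f)$, $r>0$ and $G_n:=f^n-f^n(z_0)$. Then
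\[
\frac{M(z_0,r,G_n)}{M(z_0,r/2,G_n)}\to\infty\qquad\text{as }n\to\infty.
\]
\end{lemm}

\begin{proof}
Put $\mu_n:=M(z_0,r/2,G_n)$. The disk $D(z_0,r/2)$ contains a periodic point $p$, so $\mu_n\geq|f^n(z_0)|-|f^n(p)|\to\infty$. Suppose that the quotient is bounded along a subsequence. Along a further subsequence, $G_n/\mu_n$ converges locally uniformly in $D(z_0,r)$ to a function $G$ with $G(z_0)=0$ and $M(z_0,r/2,G)=1$. If $p'\in D(z_0,r)$ is any periodic point, then $G_n(p')-G_n(p)$ is bounded, and hence $G(p')=G(p)$. Periodic points accumulate at $z_0$, so $G$ is constant. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}
It is enough to prove Theorem \ref{main2}. Note that \eqref{test} forces $g(t)\to\infty$ as $t\to0$.

Suppose first that $f$ has a multiply connected Fatou component. By Theorem \ref{known}(b), $A(f)$ contains a closed disk $E$. For small $t$, any fixed disk contains at least $c/t^2$ disjoint closed disks of radius $t$, and these contribute $c\,g(t)$ to the packing sum. So Lemma \ref{baire} applies to $E$, and $\Pk^h(A(f))=\infty$.

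Now suppose that there is no such component, and let $V$ be an open set that meets $\J(f)$. By Theorem \ref{known}(a) there is $j\geq0$ such that $V$ meets the closed set
\[
E:=\J(f)\cap f^{-j}(A_R(f))\subset A(f)\cap\J(f).
\]
In view of Lemma \ref{baire}, it remains to show that
\begin{equation}\label{goal}
\Pk_0^h\big(E\cap D(z_0,3r)\big)=\infty\qquad\text{for all }z_0\in E\text{ and }r>0 .
\end{equation}

Let $n\geq j$ and $E_n:=\J(f)\cap A_{M^{n-j}(R)}(f)$. By \eqref{levels} we have $E=f^{-n}(E_n)$. Let $\Gamma_n$ be the component of $E_n$ that contains $f^n(z_0)$. It is closed, and it is unbounded by Theorem \ref{known}(c), applied with $M^{n-j}(R)$ in place of $R$. Take
\[
G:=f^n-f^n(z_0),\qquad\Gamma:=\Gamma_n-f^n(z_0).
\]
Then $0\in\Gamma$ and $G^{-1}(\Gamma)\subset E$. Given $N\geq10^5$, Lemma \ref{ratio} allows us to choose $n$ so that the hypothesis of Proposition \ref{key} holds. Consequently
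\[
\Pk^h_\delta\big(E\cap D(z_0,3r)\big)\geq10^{-5}r^2\Big(\int_0^\delta\frac{dt}{t\,g(t)}\Big)^{-1}\qquad\text{for }\delta=\frac{25r}N .
\]
By \eqref{test} the right side tends to $\infty$ as $N\to\infty$. This proves \eqref{goal}. \qed

\section{The estimate from above}

\subsection{Entire functions with a thin tract}
In this section $h$ satisfies the hypotheses of Theorem \ref{main3}. Replacing $g$ by $\max\{g/g(t_0),1\}$ for a small $t_0>0$, we may assume that $g\geq1$, and that $g(t^2)\leq Cg(t)$ for $0<t\leq1$. The function
\[
\Lambda(L):=g(e^{-L}),\qquad L\geq0,
\]
is then non-decreasing, with $\Lambda\geq1$, $\Lambda(2L)\leq C\Lambda(L)$ and $\int_0^\infty dL/\Lambda(L)=\infty$. It follows that there is $p>0$ such that, for all $x,L,L'\geq0$,
\begin{equation}\label{doubling}
\Lambda(xL)\leq C(1+x)^p\Lambda(L),\qquad\Lambda(L+L')\leq C\Lambda(L)\Lambda(L').
\end{equation}
In particular,
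\begin{equation}\label{root}
g(t)\leq Ct^{-1/2}\qquad\text{for }0<t\leq1 .
\end{equation}

The tract of our function will be the image of a half-strip under a map $\psi$. It has to be infinitely long and to have finite area with respect to the weight $\Lambda$. The divergence of the integral in \eqref{test} makes both possible. For $k=0,1,2,3$ put
\[
\Sigma_k:=\{\zeta:\Re\zeta>-k,\ |\Im\zeta|<2+k\}.
\]

\begin{lemm}\label{strip}
There is an entire function $\psi$, real on $\mathbb R$ and univalent in $\Sigma_3$, such that $\psi(\zeta)\to\infty$ as $\zeta\to\infty$ in $\Sigma_3$. The function $\theta:=\psi'|_{\mathbb R}$ is positive and decreasing, and
\begin{gather}
\theta(L+x)\geq e^{-x/8}\theta(L)\qquad\text{for }L\in\mathbb R,\ x\geq0,\label{slow}\\
\tfrac45\theta(\Re\zeta)\leq|\psi'(\zeta)|\leq\theta(\Re\zeta),\quad|\psi(\zeta)-\psi(\Re\zeta)|\leq5\theta(\Re\zeta)\qquad\text{for }\zeta\in\Sigma_3,\label{psi}\\
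\int_0^\infty\theta(L)^2\Lambda(L)\,dL<\infty .\label{finite}
\end{gather}
\end{lemm}

\begin{proof}
Since $\int_0^\infty dL/\Lambda=\infty$, the series $\sum2^j/\Lambda(2^j)$ diverges. So does $\sum a_j$, where $a_j:=\min\{2^j/\Lambda(2^j),1\}$. For $j\geq3$ put $b_j:=a_j/(a_3+\dots+a_j)\in(0,1]$. By the Abel--Dini theorem, $\sum b_j=\infty$ and $\sum b_j^2/a_j<\infty$. In particular,
\begin{equation}\label{bj}
\sum_{j\geq3}b_j^2\,2^{-j}\Lambda(2^j)<\infty .
\end{equation}
Define the entire function
\[
\psi(\zeta):=\sum_{j\geq3}b_j\big(1-e^{-\zeta/2^j}\big),\qquad\text{so that}\quad\psi'(\zeta)=\sum_{j\geq3}b_j2^{-j}e^{-\zeta/2^j}.
\]
Then $\theta$ is positive and decreasing and satisfies \eqref{slow}. In $\Sigma_3$ every term of $\psi'$ has argument between $-5/8$ and $5/8$, and $\cos(5/8)>4/5$. Hence $\Re\psi'(\zeta)\geq\frac45\theta(\Re\zeta)$ there. This gives \eqref{psi}, and it shows that $\psi$ is univalent in the convex set $\Sigma_3$. As $\sum b_j=\infty$, we have $\psi(L)\to\infty$ as $L\to+\infty$. By \eqref{psi} the same holds as $\zeta\to\infty$ in $\Sigma_3$.

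For $L>0$ we have $\sum_j2^{-j/2}e^{-L/2^j}\leq CL^{-1/2}$, because $\sum_j(L/2^j)^{1/2}e^{-L/2^j}$ is bounded. So the Cauchy--Schwarz inequality gives
\[
\theta(L)^2\leq CL^{-1/2}\sum_{j\geq3}b_j^2\,2^{-3j/2}e^{-L/2^j}.
\]
The substitution $L=2^jx$ and \eqref{doubling} show that
\[
\int_0^\infty L^{-1/2}e^{-L/2^j}\Lambda(L)\,dL\leq C2^{j/2}\Lambda(2^j).
\]
Now \eqref{finite} follows from \eqref{bj}.
\end{proof}

Let $T_k:=\psi(\Sigma_k)$. For $z\in T_3$ put
\[
\Omega(z):=\exp\big(\exp\psi^{-1}(z)\big),\qquad L(z):=\max\{\Re\psi^{-1}(z),1\}.
\]

\begin{lemm}\label{cauchy}
There are an entire function $f_0$ and a constant $C_1$ such that $|f_0-\Omega|\leq C_1$ in $T_1$ and $|f_0|\leq C_1$ outside $T_1$.
\end{lemm}

\begin{proof}
Since $\cos y<-1/3$ for $2\leq|y|\leq4$, we have
\begin{equation}\label{decay}
|\exp(e^\zeta)|\leq C\exp(-e^{\Re\zeta}/3)\qquad\text{for }\zeta\in\overline{\Sigma_2}\setminus\Sigma_0 .
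\end{equation}
For $k=0$ and $k=2$, orient $\partial T_k=\psi(\partial\Sigma_k)$ positively and let
\[
F_k(z):=\frac1{2\pi i}\int_{\partial T_k}\frac{\Omega(t)}{t-z}\,dt .
\]
By \eqref{decay}, $F_k$ is holomorphic off $\partial T_k$. Apply Cauchy's formula to the image under $\psi$ of $\{\zeta\in\Sigma_2\setminus\overline{\Sigma_0}:\Re\zeta<x\}$, and let $x\to\infty$. This gives $F_2-F_0=\Omega$ in $T_2\setminus\overline{T_0}$. Hence
\[
f_0:=-F_0\ \text{ in }\C\setminus\overline{T_0},\qquad f_0:=\Omega-F_2\ \text{ in }T_2
\]
defines an entire function.

If $z\notin T_1$ and $\zeta\in\partial\Sigma_0$, or if $z\in T_1$ and $\zeta\in\partial\Sigma_2$, then $D(\zeta,1)\subset\Sigma_3$ and $z\notin\psi(D(\zeta,1))$. By Koebe's theorem, $|z-\psi(\zeta)|\geq|\psi'(\zeta)|/4$. Thus, with $k=0$ in the first case and $k=2$ in the second,
\[
|F_k(z)|\leq\frac2\pi\int_{\partial\Sigma_k}|\exp(e^\zeta)|\,|d\zeta|<\infty .\qedhere
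\]
\end{proof}

\begin{lemm}\label{tract}
There are $K\geq3$ and a univalent map $\Xi:\mathbb H_{K+1}\to T_0$ such that
\[
f_0(\Xi(u))=e^u\qquad\text{and}\qquad\Xi(\mathbb H_{K+1})=\{z:|f_0(z)|>e^{K+1}\}.
\]
In particular, $f_0\in\mathcal B$. If $z=\Xi(u)$ and $L=L(z)$, then $L=\Re\psi^{-1}(z)$, $|L-\log|u||\leq1$ and
\begin{equation}\label{xi}
c\,e^{-2L}|z|\leq|\Xi'(u)|\leq2\theta(L)e^{-L}.
\end{equation}
\end{lemm}

\begin{proof}
The map $\chi(W):=\psi(\log W)$ is univalent from $\mathbb H_1$ into $T_0$, and $|f_0(\chi(W))-e^W|\leq C_1$. If $K\geq3$ is large, we can therefore write $f_0\circ\chi=e^\Theta$ in $\mathbb H_{K-1}$, where $\Theta$ is holomorphic and $|\Theta(W)-W|\leq1/2$. By Cauchy's estimate, $|\Theta'-1|\leq1/2$ in $\mathbb H_K$, so $\Theta$ is univalent there. By Rouch\'e's theorem, $\Theta(\mathbb H_K)\supset\mathbb H_{K+1}$. Let $\Xi:=\chi\circ\Theta^{-1}$ on $\mathbb H_{K+1}$. Then $f_0\circ\Xi=\exp$.

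We may assume that $e^K+C_1\leq e^{K+1}$. If $|f_0(z)|>e^{K+1}$, then $z\in T_1$ and $|\Omega(z)|>e^K$. Since $|\Im\psi^{-1}(z)|<\pi$, this means that $z=\chi(W)$ for some $W\in\mathbb H_K$, and then $\Re\Theta(W)=\log|f_0(z)|>K+1$. This identifies the image of $\Xi$. It also shows that $f_0$ is a covering of infinite degree over $\{|w|>e^{K+1}\}$, so $f_0\in\mathcal B$.

Finally, let $z=\Xi(u)$ and $W=\Theta^{-1}(u)$. Then $L=\log|W|>1$, $|W-u|\leq1/2$ and $\Xi'(u)=\psi'(\log W)/(W\Theta'(W))$. By \eqref{psi},
\[
\tfrac12\theta(L)e^{-L}\leq|\Xi'(u)|\leq2\theta(L)e^{-L}.
\]
Moreover, $\theta(L)\geq ce^{-L/8}$ by \eqref{slow}, and $|z|\leq CL$ because $\psi'$ is bounded in $\Sigma_3$. This gives \eqref{xi}.
\end{proof}

\subsection{Proof of Theorem \ref{main3}}
Let $f:=e^{-\tau}f_0\in\mathcal B$, where $\tau\geq K+7$ is so large that $f(\overline{D(0,e^2)})\subset\mathbb D$. We will increase $\tau$ once more at the end; the constants $c$ and $C$ do not depend on it. By Montel's theorem, $D(0,e^2)$ lies in the Fatou set. Put
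\[
X:=\{z:|f(z)|>1\}=\Xi(\mathbb H_\tau).
\]
Then $X\subset\{|z|>e^2\}$, and every point of $\J:=\J(f)$ has the form $\Xi(u)$ with $\Re u\geq\tau+2$. For $|z|>1$ and $z\notin\J$ let
\[
d(z):=\min\Big\{1,\frac{\dist(z,\J)}{|z|}\Big\},\qquad\Phi(z):=g(d(z)).
\]
Note that $\Phi(z)\geq g(\dist(z,\J))$. For a measurable function $\phi\geq0$ on $\{|z|>1\}$ we use the norm
\[
\|\phi\|:=\sup_{r\geq1}\int_{r<|z|<er}\phi(z)\,\frac{dA(z)}{|z|^2}.
\]
We will show that $|\J|=0$ and $\|\Phi\|<\infty$. Then Lemma \ref{integral} gives $\Pk^h(\J)=0$, and the theorem follows because $I(f)\subset\J$. As in the upper estimate of \cite{Pet}, the point is that each further step spent in the tract reduces the relevant area by a small factor.

\smallskip
\emph{Step 1. Let $\mathcal T\phi(z):=\Lambda(L(z))\,\phi(f(z))$ for $z\in X$, and $\mathcal T\phi:=0$ elsewhere. Then $\|\mathcal T\phi\|\leq\eps(\tau)\|\phi\|$, where $\eps(\tau)\to0$ as $\tau\to\infty$.}

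Put $\kappa(u):=\Lambda(\log|u|)\,\theta(\log|u|)^2/|u|^2$. We substitute $z=\Xi(u)$ and use Lemma \ref{tract}, \eqref{doubling} and \eqref{slow} to obtain
\[
\|\mathcal T\phi\|\leq\int_X\Lambda(L(z))\,\phi(f(z))\,dA(z)\leq C\int_{\mathbb H_\tau}\kappa(u)\,\phi(e^{u-\tau})\,dA(u).
\]
Tile $\mathbb H_\tau$ by rectangles $Q$ of width $1$ and height $2\pi$. The integral of $\phi(e^{u-\tau})$ over each $Q$ is at most $\|\phi\|$. On $Q$ the function $\log|u|$ exceeds $1$ and varies by less than $1$, so $\sup_Q\kappa\leq C\inf_Q\kappa$. Hence
\[
\|\mathcal T\phi\|\leq C\|\phi\|\int_{|u|>\tau}\kappa\,dA=2\pi C\|\phi\|\int_{\log\tau}^\infty\theta(L)^2\Lambda(L)\,dL,
\]
and the claim follows from \eqref{finite}.

\smallskip
\emph{Step 2. There is a constant $C_2$, independent of $\tau$, such that $\Phi\leq C_2\mathcal T\Phi$ on $X\setminus\J$.}

Let $z=\Xi(u)\in X\setminus\J$ and $w:=f(z)=e^{u-\tau}$. The disk $D(u,d(w)/2)$ lies in $\mathbb H_{K+1}$. The map $f\circ\Xi$ sends it into $D(w,d(w)|w|)$, which is disjoint from $\J$. So its image under $\Xi$ is disjoint from $\J$, and Koebe's theorem gives $\dist(z,\J)\geq d(w)|\Xi'(u)|/8$. By \eqref{xi},
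\[
d(z)\geq c\,e^{-2L(z)}d(w).
\]
Since $\Phi=\Lambda(\log(1/d))$ and $L(z)\geq1$, the claim follows from \eqref{doubling}.

\smallskip
\emph{Step 3. Let $Y_0:=\{z:|z|>1,\ |f(z)|\leq1\}$. Then $\|\Phi\one_{Y_0}\|<\infty$.}

We claim that for $z\in Y_0\setminus\mathbb R$,
\begin{equation}\label{exit}
\Phi(z)\leq C\Big(\frac{|z|}{|\Im z|}\Big)^{1/2}+C\Lambda(L(z))\one_{T_1}(z).
\end{equation}
This is clear if $d(z)\geq1/2$. Otherwise let $x\in\J$ be a point nearest to $z$, so that $|z-x|=d(z)|z|$ and $|z|\leq2|x|$. Write $x=\Xi(u)=\psi(\zeta)$, with $\Re u\geq\tau+2$ and $\zeta\in\Sigma_0$.

Suppose that $z\notin\psi(D(\zeta,1))$. Koebe's theorem and \eqref{psi} give $|z-x|\geq\theta(\Re\zeta)/5$. Since $\psi$ is real on $\mathbb R$, \eqref{psi} also gives $|\Im x|\leq5\theta(\Re\zeta)$. Hence $|\Im z|\leq26|z-x|$, that is, $d(z)\geq|\Im z|/(26|z|)$. Now \eqref{exit} follows from \eqref{root}.

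Suppose instead that $z\in\psi(D(\zeta,1))$. Then $z\in T_1$ and $|L(z)-L(x)|\leq1$. The set $\Xi(D(u,2))$ lies in $X$ and so does not contain $z$. By Koebe's theorem and \eqref{xi},
\[
d(z)\geq\frac{|\Xi'(u)|}{4|x|}\geq c\,e^{-2L(z)}.
\]
In this case \eqref{exit} follows from \eqref{doubling}.

The first term in \eqref{exit} has finite norm because $|\sin t|^{-1/2}$ is integrable over $[0,2\pi]$. So has the second, because by \eqref{psi} and \eqref{finite}
\[
\int_{T_1}\Lambda(L(z))\,dA(z)\leq6\int_{-1}^\infty\Lambda(\max\{x,1\})\,\theta(x)^2\,dx<\infty .
\]

\smallskip
\emph{Conclusion.} Fix $\tau$ so large that $\eps(\tau)\leq1/2$ and $C_2\eps(\tau)\leq1/2$. Let $Z_0:=\{|z|>1\}$, and for $k\geq1$ put
\[
Y_k:=f^{-1}(Y_{k-1}),\qquad Z_k:=f^{-1}(Z_{k-1}).
\]
For $k\geq1$ both sets lie in $X$. Since $\Lambda\geq1$, we have $\one_{Z_k}\leq\mathcal T\one_{Z_{k-1}}$, and Step 1 gives $\|\one_{Z_k}\|\leq2\pi\cdot2^{-k}$. Thus $\bigcap Z_k$ has area zero. This set contains $\J$, so $|\J|=0$.

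Every other point of $Z_0$ belongs to some $Y_k$, and the sets $Y_k$ are disjoint from $\J$. By Step 2, $\Phi\one_{Y_k}\leq C_2\mathcal T(\Phi\one_{Y_{k-1}})$. Steps 1 and 3 now give
\[
\|\Phi\|\leq\sum_{k\geq0}\|\Phi\one_{Y_k}\|\leq\sum_{k\geq0}2^{-k}\|\Phi\one_{Y_0}\|<\infty .
\]
This proves Theorem \ref{main3}. \qed

\end{document}
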